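# The outer Lipschitz classification of real surface germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all germs of semialgebraic surfaces up to outer bi-Lipschitz equivalence. The classification holds more generally for surfaces definable in a polynomially bounded o-minimal structure. The complete invariant is a finite decorated tree, and we determine exactly which trees occur. The tree is invariant under arbitrary bi-Lipschitz maps, definable or not. Consequently, bi-Lipschitz equivalent surface germs are definably bi-Lipschitz equivalent, and equivalence of semialgebraic surface germs is decidable.

## 1. Introduction

Fix a polynomially bounded o-minimal structure over $\mathbb R$ with field of exponents $\mathbb F$. The main examples are the semialgebraic and the globally subanalytic sets, with $\mathbb F=\mathbb Q$. A *surface germ* is the germ at $0$ of a closed definable set $X\subset\mathbb R^n$ with $0\in X$ and $\dim X\le2$. Two germs are *equivalent* if there is a germ of homeomorphism $(X,0)\to(Y,0)$ that is bi-Lipschitz for the Euclidean (outer) distances. This map is not assumed to be definable.

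**Previous results.** By theorems of Mostowski [Mo] and Valette [Va], a definable family contains finitely many equivalence classes. Birbrair [Bi] classified surface germs for the inner metric in 1999, and Birbrair and Fernandes [BF] classified curve germs for the outer metric. The outer classification of surface germs has remained open; see [BG2] and [CMS]. The main partial results are these.

- Birbrair, Fernandes, Gabrielov and Grandjean [BFGG] classified function germs on the plane up to contact equivalence by *pizzas*. This treats the union of a Hölder triangle with a graph over it.
- Gabrielov and Souza [GS] classified *snakes*, and Costa, Medeiros and Souza [CMS] classified *circular snakes*, both up to a weaker equivalence.
- Birbrair and Gabrielov [BG1] introduced the *$\sigma\tau$-pizza* for unions of two normally embedded Hölder triangles that satisfy a boundary condition. In [BG3] they proved that it is complete for such pairs and solved its realization problem.

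**New results.** We solve the general problem. Section 2 defines finite combinatorial objects called *diagrams*, and says when a diagram is *reduced*. Section 4 attaches an explicit surface germ $X(D)$ to each diagram $D$.

**Theorem A.**

1. *Every surface germ is definably equivalent to $X(D)$ for some reduced diagram $D$.*
2. *If $D$ and $D'$ are reduced and $X(D)$ is equivalent to $X(D')$, then $D$ and $D'$ are isomorphic.*

*Thus $D\mapsto X(D)$ is a bijection from isomorphism classes of reduced diagrams to equivalence classes of surface germs.*

There is no restriction on the singular locus or on the ambient dimension.

**Corollary B.**

1. *Equivalent surface germs are equivalent by a definable map that preserves the distance to the origin.*
2. *There is an algorithm that computes the reduced diagram of a semialgebraic surface germ given with real algebraic coefficients. Hence equivalence of such germs is decidable.*
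3. *For $n\ge5$, the reduced diagram is a complete invariant of ambient bi-Lipschitz equivalence of semialgebraic surface germs in $\mathbb R^n$.*

Theorem C in Section 8 extends the classification to germs with marked subsets. It covers non-closed germs and arbitrary finite tuples of Hölder triangles. We do not treat the ambient classification in $\mathbb R^3$ or $\mathbb R^4$.

**Method and credits.** We regard the space of arcs of $X$, its Valette link, as a curve over a valued field. The invariant records the balls in which this curve is not a product. The idea of a tree of non-trivial balls comes from Halupczok [Ha] and Bradley-Williams and Halupczok [BH], who use it for a different equivalence relation. The affine functions in a diagram play the role of the width functions of [BFGG]. Lemma 5.1 is an elementary one-dimensional substitute for Valette's regular vector theorem [Va]. Proposition 4.2 adapts the pancake metric and the normal embedding construction [KO, BM].

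## 2. Diagrams

Informally, one looks at $X\cap\{|x|=t\}$ at scale $t^\rho$ and lets $\rho$ grow. Along an edge of the tree one sees strands running towards a centre. At distance $t^\rho$ from the centre, strands $i$ and $j$ are about $t^{q_{ij}(\rho)}$ apart. At a vertex the strands are reconnected.

**Definition 2.1.** A *diagram* $D$ consists of the following data.

**(D1)** A finite rooted tree with an *exponent* $\alpha_w\in\mathbb F\cup\{\infty\}$ at each vertex $w$. The root has exponent $1$, and exponents strictly increase away from the root. We write $e=(u,w)$ for the edge from $u$ to its child $w$. A vertex is *finite* or *infinite* according to its exponent. A *leaf* is a non-root vertex without children.

**(D2)** For each edge $e=(u,w)$, a finite set $S_e$ of *strands*, which may be empty unless $w$ is a finite leaf. For distinct $i,j\in S_e$, an affine function $q_{ij}(\rho)=q_{ji}(\rho)=a_{ij}\rho+b_{ij}$ with coefficients in $\mathbb F$. We put $q_{ii}=\infty$ and require, for all finite $\rho\in[\alpha_u,\alpha_w]$,
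$$q_{ij}(\rho)\ge\rho,\qquad q_{ik}(\rho)\ge\min\{q_{ij}(\rho),q_{jk}(\rho)\}.$$

**(D3)** For each finite vertex $w$, an involution $\iota_w$ of the disjoint union of the sets $S_e$ over the edges $e$ at $w$. Two strands $i,j$ lie in the same *bundle at $w$* if they belong to the same edge and $q_{ij}(\alpha_w)>\alpha_w$. We require $\iota_w$ to map each bundle onto a different bundle, preserving the numbers $q_{ij}(\alpha_w)$ within it.

An *isomorphism* of diagrams is an isomorphism of rooted trees, together with bijections of the strand sets, that preserves all these data.

A non-root vertex $w$ is *removable* if it has exactly one child, $\iota_w$ maps the strands of the incoming edge bijectively onto those of the outgoing edge, and $q_{\iota_wi,\iota_wj}=q_{ij}$ as affine functions.

A leaf $w$, with edge $e=(u,w)$, is *trivial* if $S_e=A\sqcup A'$ with $A\neq\emptyset$ and there is a bijection $i\mapsto i'$ from $A$ to $A'$ such that:

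- for all $i,j\in A$, the function $q_{ij}=q_{i'j'}$ is constant and $q_{ij'}(\rho)=\rho$;
- if $w$ is finite, then $\iota_w(i)=i'$.

The constants $q_{ij}$ are at least $\alpha_w$. Hence $A$ and $A'$ are bundles at $u$, and $|A|=1$ if $w$ is infinite. A trivial leaf is a *coil* if $\iota_u(A')=A$. Its *monodromy* is the permutation $g(i)=\iota_u(i')$ of $A$, which preserves the constants $q_{ij}$.

**Definition 2.2.** A diagram is *reduced* if it has no removable vertex, and every trivial leaf is a coil with exponent $\min_{i,j\in A}q_{ij}$. (This minimum is $\infty$ when $|A|=1$.)

**Examples.** These are not used in the proofs.

1. The horn $\{x^2+y^2=z^{2\beta},\ z\ge0\}$ with $\beta>1$ has an edge without strands from the root to a vertex of exponent $\beta$. That vertex carries one coil, with $|A|=1$.
2. The complex cusp $\{y^2=x^3\}\subset\mathbb C^2$ has one coil at the root, with $|A|=2$, $q_{12}=3/2$ and $g=(12)$.
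3. Let $X=\{|y|\le x,\ z(z-y^2-x^{2\beta})=0\}$ with $\beta>1$. The root has three children. One is a leaf of exponent $\beta$, whose edge has two pairs of strands, with $q=2\rho$ within a pair and $q=\rho$ between the pairs. Each of the other two has exponent $2$, is reached by two strands with $q=2$, and has two infinite children, which are boundary arcs of $X$.

## 3. Valued fields

Let $K$ be the field of germs at $0^+$ of definable functions of one variable $t$. It is an elementary extension of our structure, so the usual o-minimal calculus [Dr] holds in $K$. Definable sets and maps over $K$ are the germs of definable families $(C_t)$ and $(\phi_t)$. Each nonzero $a\in K$ is asymptotic to a nonzero real multiple of $t^{\nu(a)}$. The *order* $\nu$ is a valuation with value group $\mathbb F$. Over $K$, "Lipschitz" always means with a real constant.

To handle non-definable maps we also use a nonprincipal ultrapower ${}^*\mathbb R$ of $\mathbb R$ over $\mathbb N$. Its valuation $\nu$ is defined by $\nu(a)\ge0$ if and only if $a$ is finite. The value group is an ordered real vector space. We fix a positive infinitesimal $\tau$ and embed $\mathbb F$ in the value group by $\nu(\tau)=1$.

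In either field, $\Gamma$ denotes the value group and $\mathfrak m_\rho=\{s:\nu(s)>\rho\}$. The order of a vector is the order of its norm. The inequalities in (D2) remain valid for $\rho\in\Gamma$, since they compare piecewise affine functions with breakpoints in $\mathbb F$.

An *order function* on a set is a symmetric function $\omega$ with values in $\Gamma\cup\{\infty\}$, infinite exactly on the diagonal, such that $\omega(x,z)\ge\min\{\omega(x,y),\omega(y,z)\}$. The basic example is $\nu(x-y)$. A product carries the minimum of the order functions of its factors. An *isometry* is a bijection preserving the order function. The *open ball* of radius $\rho$ about $x$ is $\{y:\omega(x,y)>\rho\}$.

Let $C\subset K^n$ be definable, with $|x|\le Mt$ on $C$ for some real $M$. Define the germ
$$\widehat C=\{0\}\cup\{(t,x):t>0,\ x\in C_t\}\subset\mathbb R^{1+n}.$$
The *Valette link* $V(X)\subset K^n$ of a surface germ is given by the family $X\cap\{|x|=t\}$. It is closed and has dimension at most one. The map $x\mapsto(|x|,x)$ is a definable equivalence $X\to\widehat{V(X)}$.

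The next lemma is a form of the arc criterion of Fernandes [Fe]; see also [BG3].

**Lemma 3.1.** *Let $\phi:C\to C'$ be a definable map between such sets with $\nu(\phi x-\phi y)\ge\nu(x-y)$ for all $x,y$. Then $\Phi(t,x)=(t,\phi_t(x))$ is a Lipschitz germ $\widehat C\to\widehat{C'}$. In particular, a definable isometry induces a definable equivalence.*

*Proof.* Otherwise, definable choice gives curves $p(\varepsilon),p'(\varepsilon)\to0$ in $\widehat C$ with $|\Phi p-\Phi p'|/|p-p'|\to\infty$. Neither curve is identically zero, because $|\Phi p|\asymp|p|$. By monotonicity, $p=(a,\gamma(a))$ and $p'=(b,\gamma'(b))$, where $\gamma,\gamma'\in C$ and $a,b$ are functions of $\varepsilon$.

A definable function that is $O(t)$ has bounded derivative near $0$. Therefore
$$|p-p'|\asymp|a-b|+|\gamma(a)-\gamma'(a)|.$$
The same estimate holds for $|\Phi p-\Phi p'|$, with $\phi\gamma$ and $\phi\gamma'$ in place of $\gamma$ and $\gamma'$. The hypothesis now bounds the ratio, a contradiction. ∎

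We also use the preparation theorem of van den Dries and Speissegger [DS]; see also [No]. It says that a definable function $f(y,x)$, with $x\in\mathbb R$, is piecewise of the form $|x-\theta(y)|^a c(y)\eta(y,x)$. Here there are finitely many definable pieces, $a\in\mathbb F$, the functions $\theta,c,\eta$ are definable, and $|\eta-1|<1/2$. Taking $y=t$ gives:

**(P)** *For every definable $f:K\to K$ there is a finite set $Z\subset K$ such that, on each interval of $K\setminus Z$, either $f=0$ or $\nu(f(x))=a\,\nu(x-\zeta)+b$ for some fixed $a,b\in\mathbb F$ and $\zeta\in Z$.*

## 4. The model of a diagram

Work in $K$ or in ${}^*\mathbb R$. Let $t>0$ have order $1$; in $K$ it is the identity germ. Put $t^\infty=0$.

### The graph and its order function

For an edge $e=(u,w)$ let $I_e=[t^{\alpha_w},t^{\alpha_u}]$. The *model* $C_t(D)$ is a graph built from the sets $S_e\times I_e$ and one point $[w]$ for each infinite vertex $w$. For every strand $i$ of an edge at $w$ we identify
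$$(i,t^{\alpha_w})\sim(\iota_wi,t^{\alpha_w})\quad\text{if $w$ is finite},\qquad (i,0)\sim[w]\quad\text{if $w$ is infinite}.$$
We also call the segment $\{i\}\times I_e$ a strand. The second coordinate defines a function $r$ on the model, with $r([w])=0$.

Let $|D|$ be the tree in which each edge $(u,w)$ is the interval $[\alpha_u,\alpha_w]$ of $\Gamma\cup\{\infty\}$. Call this coordinate the *height*. The *level* of a point $x$ of the model is $\lambda(x)=\nu(r(x))$. Its *position* $\pi(x)\in|D|$ is the point of height $\lambda(x)$ on the edge of its strand, and $\pi([w])=w$. Let $m(x,y)$ be the height of the last common point of the paths from the root to $\pi(x)$ and to $\pi(y)$.

We partition the points of finite level into *boxes*. Let $x=(i,r_0)\in S_e\times I_e$ have level $\lambda$, and put $F=\{j\in S_e:q_{ij}(\lambda)>\lambda\}$.

- Suppose $r_0+\mathfrak m_\lambda$ contains no endpoint of $I_e$. Then the box of $x$ is $F\times(r_0+\mathfrak m_\lambda)$. We give $(j,r)$ the coordinates $(j,r-r_0)$.
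- Suppose it contains the endpoint $t^{\alpha_w}$, where $w$ is either end of $e$. Then $F$ is a bundle at $w$. The box consists of the points $(j,r)$ and $(\iota_wj,r)$ with $j\in F$ and $r-t^{\alpha_w}\in\mathfrak m_\lambda$. We give them the coordinates $(j,|r-t^{\alpha_w}|)$ and $(j,-|r-t^{\alpha_w}|)$ respectively.

In both cases the coordinates identify the box with $F\times\mathfrak m_\lambda$. Define
$$
\omega(x,y)=
\begin{cases}
\min\{q_{jk}(\lambda),\ \nu(s-s')\}&\text{if $x=(j,s)$ and $y=(k,s')$ lie in one box of level $\lambda$},\\
m(x,y)&\text{otherwise.}
\end{cases}
\tag{1}
$$
This is an order function. Indeed, $m$ satisfies the ultrametric inequality, $\pi$ is constant on a box, and orders within a box exceed its level. Two facts follow directly from (1).

**(M1)** Let $i,j$ be strands of $e=(u,w)$, and let $x=(i,r)$ have level $\lambda\in(\alpha_u,\alpha_w)$. The maximum of $\omega(x,\cdot)$ on the strand $j$ is $q_{ij}(\lambda)$. It is attained at $(j,r)$.

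**(M2)** Consider the open ball of radius $\rho\ge1$ about $x$. If $\rho\ge\lambda(x)$, it lies in the box of $x$. Otherwise it is one of the sets $B(e,\rho)$, where $e=(u,w)$ and $\alpha_u\le\rho<\alpha_w$. Here $B(e,\rho)$ consists of the points whose position is on $e$ at height $>\rho$, or is in the subtree rooted at $w$. Every $B(e,\rho)$ is nonempty, by the condition on finite leaves in (D2).

Now let $w$ be a trivial leaf with edge $e=(u,w)$, and put $L=t^{\alpha_u}-t^{\alpha_w}$. Parametrize the union $N$ of the strands of $e$ by $A\times[-L,L]$, where $(i,r)$ has coordinates $(i,r-t^{\alpha_w})$ and $(i',r)$ has coordinates $(i,t^{\alpha_w}-r)$. For a coil, $(i,-L)$ is glued to $(g(i),L)$. In that case $N$ is a union of circles, one for each orbit of $g$.

**Lemma 4.1.** *For a trivial leaf, these coordinates give an isometry $B(e,\alpha_u)\to A\times\mathfrak m_{\alpha_u}$, where $A$ carries the order function $(q_{ij})$.*

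*Proof.* Let $x=(j,s)$ and $y=(k,s')$, and put $\mu=\min\{q_{jk},\nu(s-s')\}$. We have $\lambda(x)=\min\{\nu(s),\alpha_w\}$ and $q_{jk}\ge\alpha_w$. Hence
$$\mu\ge\min\{\lambda(x),\lambda(y)\}=m(x,y).$$
By the description of boxes, the inequality is strict exactly when $x$ and $y$ share a box. In both cases (1) gives $\omega(x,y)=\mu$. ∎

### Realization

**Proposition 4.2.** *There is a map $\Psi_t$ from $C_t(D)$ to an affine space such that $|\Psi_t|_\infty\le t$ and*
$$\nu(\Psi_tx-\Psi_ty)=\omega(x,y).$$
*It is defined by the same formula in both fields. The formula uses only the ordered field operations and power functions whose exponents occur in $D$.*

*Proof.* For a vertex $w$, let $C_w$ be the set of points with $r\le t^{\alpha_w}$ whose position lies in the subtree rooted at $w$. Allow three kinds of *steps*:

- (a) from $(i,r)$ to $(i,r')$, at cost $|r-r'|$;
- (b) from $(i,r)$ to $(j,r)$, for distinct $i,j\in S_e$ and $r>0$, at cost $r^{a_{ij}}t^{b_{ij}}$;
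- (c) between two points of $C_w$, at cost $t^{\alpha_w}$.

Let $d(x,y)$ be the infimum of the total costs of chains of steps from $x$ to $y$. Step (c) at the root gives $d\le t$.

Call the strands and the points $[w]$ *pieces*. No step changes $r$ by more than its cost. So if two nonconsecutive points of a chain lie on one piece, the part between them can be replaced by at most one step (a), at no extra cost. Chains of bounded length therefore suffice. Hence the infimum exists, $d$ is definable and satisfies the triangle inequality, and $|r(x)-r(y)|\le d(x,y)$.

We claim that $\nu(d(x,y))=\omega(x,y)$. First, the endpoints of each step satisfy $\omega\ge\nu(\text{cost})$. For (a) and (b), either the endpoints share a box and equality holds, or $\nu(\text{cost})=m$. For (c), we have $m\ge\alpha_w$. The ultrametric inequality gives $\nu(d(x,y))\le\omega(x,y)$.

Conversely, two points of one box are joined by at most two steps (a) and one step (b), with costs of order at least $\omega(x,y)$. For any other pair, let $w$ be the first vertex at or beyond the last common point of the paths to $\pi(x)$ and $\pi(y)$. Each of $x,y$ either lies in $C_w$, or lies on a strand of the incoming edge of $w$ at level at least $m(x,y)$. In the second case, one step (a) of cost at most $r$ takes it into $C_w$. One step (c) completes a chain whose costs all have order at least $m(x,y)$. This proves the claim.

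Now put
$$\Psi_t(x)=\bigl(r(x),\ (d(x,P))_P\bigr),$$
where $P$ runs over the pieces. Each coordinate is $1$-Lipschitz for $d$. If $x,y'\in P$, then for every $y$
$$d(x,y)\le|r(x)-r(y')|+d(y',y)\le|r(x)-r(y)|+2d(y',y).$$
Taking the infimum over $y'$ and using $d(x,P)=0$ gives $d(x,y)\le3|\Psi_tx-\Psi_ty|_\infty$. ∎

Working over $K$, define
$$X(D)=\widehat{\Psi_t(C_t(D))}.$$

For a strand $i$ of $(u,w)$ and $0\le\xi\le1$, put
$$x_t(i,\xi)=\bigl(i,\ t^{\alpha_w}+\xi(t^{\alpha_u}-t^{\alpha_w})\bigr).$$
Over $K$, the map $\xi t\mapsto\Psi_t(x_t(i,\xi))$ on $[0,t]$ satisfies the hypothesis of Lemma 3.1. Hence the real map
$$(t,\xi t)\longmapsto\Psi_t(x_t(i,\xi))\quad\text{is Lipschitz near }0.\tag{2}$$
So is each map $t\mapsto\Psi_t([w])$. In particular, $X(D)$ is a finite union of definable Lipschitz images of closed triangles and segments. It is therefore a surface germ.

## 5. Every link is a model

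**Lemma 5.1.** *Let $C\subset K^n$ be closed, bounded and definable, with $\dim C\le1$. There is a definable Lipschitz function $\ell:K^n\to K$ with $\ell(0)=0$ such that $\{(\ell(p),p):p\in C\}$ is a finite union of points and graphs of definable Lipschitz maps $[a,b]\to K^n$. The graphs meet only at their endpoints.*

*Proof.* Use $C^1$ cell decomposition, and cut wherever the largest coordinate of the tangent vector changes. This splits $C$ into finitely many points and disjoint open $C^1$ curves $\gamma_1,\dots,\gamma_N$. Each $\gamma_k$ is parametrized by a coordinate $x_{j(k)}$, and $|\gamma_k'|_\infty\le1$.

Put $\ell_0=0$ and
$$\ell_k(x)=\ell_{k-1}(x)+3^{-k}h_k(x_{j(k)}).$$
Here $h_k$ is continuous and piecewise linear, with slopes $\pm1$ and $h_k(0)=0$. Outside a finite set, we give it slope $+1$ where $(\ell_{k-1}\circ\gamma_k)'\ge0$ and slope $-1$ elsewhere. By o-minimality it has finitely many breakpoints.

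Then $|(\ell_k\circ\gamma_k)'|\ge3^{-k}$. So $\ell=\ell_N$ satisfies, outside a finite set,
$$|(\ell\circ\gamma_k)'|\ge3^{-k}-\sum_{l>k}3^{-l}\ge\tfrac12\,3^{-k}.$$
Cut the curves further so that this derivative is continuous on each. By the mean value theorem, $\ell$ is bi-Lipschitz from each resulting curve onto an interval. Take closures. ∎

**Proposition 5.2.** *For every surface germ $X$ there are a diagram $D$ and a definable isometry $C_t(D)\to V(X)$.*

*Proof.* Replace $V(X)$ by the isometric set $C\subset K\times K^n$ given by Lemma 5.1. All its points have order at least $1$. If $C$ is empty, take the diagram consisting of the root alone. Assume now that $C\ne\emptyset$.

*Step 1: preparation.* Let $f_i$ be the maps whose graphs occur in $C$. Apply (P) to the functions $|f_i-f_j|$, extended by zero. Let $Z\subset K$ be a finite set containing all the resulting sets, the endpoints of all the domains, and the first coordinates of the remaining points of $C$. Cut all graphs over $Z$, and put $\Sigma=C\cap(Z\times K^n)$.

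A *gap* is an interval between consecutive points of $Z$. Now $C$ consists of the finite set $\Sigma$ and finitely many disjoint graphs over open gaps. Two distinct graphs over one gap satisfy
$$\nu(f_i(x)-f_j(x))=a\,\nu(x-\zeta)+b\tag{3}$$
for some $a,b\in\mathbb F$ and $\zeta\in Z$.

Let $E$ be the finite set consisting of $1$, $\infty$, all $\nu(\sigma-\sigma')$ with $\sigma,\sigma'\in\Sigma$, and all $\nu(z-z')\ge1$ with $z,z'\in Z$.

*Step 2: the tree.* For $p\in C$ and $\rho\ge1$, let $\langle p,\rho\rangle$ be the closed ball $\{p'\in C:\nu(p'-p)\ge\rho\}$, labelled by its radius $\rho$. The vertices of $D$ are the $\langle\sigma,\alpha\rangle$ with $\sigma\in\Sigma$ and $\alpha\in E$, with exponent $\alpha$. An edge joins $\langle\sigma,\alpha\rangle$ to $\langle\sigma,\beta\rangle$ when $\alpha<\beta$ are consecutive in $E$. The infinite vertices are the points of $\Sigma$. Since $E$ contains every $\nu(\sigma-\sigma')$, the points of $|D|$ are exactly the $\langle\sigma,\rho\rangle$ with $\sigma\in\Sigma$ and $1\le\rho\le\infty$.

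*Step 3: the strands.* Let $[z,z']$ be a gap that carries a graph. Put $\kappa=\nu(z'-z)\in E$ and $c=(z'-z)/(2t^\kappa)$, so that $\nu(c)=0$. Parametrize the left and right halves of the gap by
$$x=z+cr\quad\text{and}\quad x=z'-cr,\qquad0\le r\le t^\kappa.$$
Cut each half into the *base intervals* $t^\beta\le r\le t^\alpha$, where $\alpha<\beta$ are consecutive in $E$ and $\alpha\ge\kappa$.

A strand is the part of a graph over a base interval. Its *anchor* $\sigma\in\Sigma$ is the point of that graph at $r=0$. We assign the strand to the edge from $\langle\sigma,\alpha\rangle$ to $\langle\sigma,\beta\rangle$.

On the left half, $z$ is a nearest point of $Z$ to $x$. Hence
$$\nu(x-\zeta)=\min\{\nu(r),\nu(z-\zeta)\}\qquad\text{for all }\zeta\in Z,\tag{4}$$
and similarly on the right half. By (3) and (4), distinct strands $i,j$ over one base interval satisfy $\nu(f_i(x)-f_j(x))=q_{ij}(\nu(r))$ for $r>0$, where $q_{ij}$ is affine. We need two observations.

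**(i)** *Let $i,j$ lie over the same base interval. If they belong to the same edge, then $q_{ij}(\rho)\ge\rho$ on $[\alpha,\beta]$. Otherwise $q_{ij}$ is a constant $\le\alpha$.*

Let $\delta\in E$ be the order of the difference of their anchors. The difference $f_i-f_j$ changes by an amount of order at least $\nu(r)$ between $0$ and $r$. If the edge is the same, then $\delta\ge\beta$, which gives the first claim. Otherwise $\delta\le\alpha$. Then $q_{ij}(\rho)=\delta$ for $\alpha<\rho<\beta$, and so $q_{ij}$ is identically $\delta$.

**(ii)** *Two strands of one edge that both lie over left halves, or both over right halves, have the same base interval.*

Suppose they lie over left halves of gaps with left endpoints $z_1<z_2$. The first gap lies between $z_1$ and $z_2$, so $\nu(z_2-z_1)\le\alpha$. But the difference of the anchors has order at least $\beta$, a contradiction. Right halves are treated in the same way.

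Thus $q_{ij}$ is defined for strands of one edge that lie on the same side. For strands on opposite sides put $q_{ij}(\rho)=\rho$. Then (D2) holds.

*Step 4: the involutions.* A cut point $p\in C$ with $r=t^\alpha>0$ is an end of exactly two strands. This includes the points over midpoints of gaps. Both strands belong to edges at the vertex $w=\langle p,\alpha\rangle$. Let $\iota_w$ exchange them.

By (i) and (ii), the bundle at $w$ of either strand consists of all strands over its base interval whose corresponding ends $p'$ satisfy $\nu(p'-p)>\alpha$. Within a bundle, $q_{ij}(\alpha)$ is the order of the difference of these ends. Hence (D3) holds. The parametrizations of Step 3 now give a definable bijection $C_t(D)\to C$.

*Step 5: this bijection is an isometry.* Let $p=(x,f_i(x))$ have finite level $\lambda$. By (3) and (4), the set $x+\mathfrak m_\lambda$ lies in one open gap, and every $\nu(f_j-f_k)$ is constant on it. Since the maps are Lipschitz, for $x',x''\in x+\mathfrak m_\lambda$ we get
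$$\nu\bigl((x',f_j(x'))-(x'',f_k(x''))\bigr)=\min\{\nu(x'-x''),\ \nu(f_j(x)-f_k(x))\}.$$
Together with (i) and (ii), this shows that the box of $p$ is exactly $\{p'\in C:\nu(p'-p)>\lambda\}$. It also shows that the bijection is isometric on the box, because the box coordinate is $\pm x'/c$ up to a constant.

Finally, let $p\ne p'$ have levels $\lambda,\lambda'$ and not share a box. By the preceding paragraph, $\nu(p-p')\le\min\{\lambda,\lambda'\}$. Their positions are $\langle p,\lambda\rangle$ and $\langle p',\lambda'\rangle$. Therefore
$$\omega(p,p')=m(p,p')=\min\{\lambda,\lambda',\nu(p-p')\}=\nu(p-p').\qquad∎$$

## 6. Reduction

**Proposition 6.1.** *Over $K$, the model of any diagram is definably isometric to the model of a reduced diagram.*

*Proof.* We use three moves.

*Erasing a removable vertex.* Merge its two edges and concatenate their strands. This does not change the graph, the function $r$, the positions or the boxes, so it does not change $\omega$.

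For the other two moves, let $w$ be a trivial leaf with edge $e=(u,w)$. Use the notation $N$, $L$ of Lemma 4.1. By that lemma, formula (1) remains valid if we regard $B(e,\alpha_u)$ as a single box with position $u$. We do so below.

*Deleting a trivial leaf that is not a coil.* The bundles $\iota_uA$ and $\iota_uA'$ are distinct and belong to edges other than $e$. Delete $e$ and $w$, and pair $\iota_u(i)$ with $\iota_u(i')$ for each $i\in A$. The result is a diagram.

In the parameter interval of $\iota_uA$, let $J$ be the subinterval of length $t^{\alpha_u}/2$ that has $t^{\alpha_u}$ as an endpoint. All its points have order $\alpha_u$. In the old model, $(\iota_uA\times J)\cup N$ is a product $A\times J^+$, where $J^+$ is $J$ prolonged by length $2L$. Map $J^+$ affinely onto $J$, fixing their common endpoint, and use the identity on the rest of the model.

This is a definable bijection onto the new model. It preserves positions and maps boxes onto boxes. In each box it preserves the numbers $q_{jk}(\lambda)$, and changes the coordinate $s$ by a monotone piecewise affine map whose slopes have order $0$. By (1) it is an isometry.

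*Normalizing a coil.* Replace $\alpha_w$ by $\min_{i,j\in A}q_{ij}$, and discard $\iota_w$ if this is $\infty$. The result is a diagram. Rescale $[-L,L]$ linearly to its new length. The scaling factor has order $0$, so this is an isometry for the same reason.

The first two moves lower the number of vertices. Apply them as long as possible, then normalize all coils. ∎

Propositions 4.2, 5.2 and 6.1, together with Lemma 3.1, prove Theorem A(1).

## 7. Uniqueness

We now prove Theorem A(2). An equivalence need not preserve arcs or the distance to the origin, so it need not act on Valette links. It does act on ${}^*\mathbb R$-points, and we work over that field throughout this section.

An *internal isometry* between subsets of internal metric spaces is an isometry, in the sense of Section 3, such that it and its inverse are restrictions of internal maps. Continuity refers to the $\varepsilon$–$\delta$ definition with $\varepsilon,\delta\in{}^*\mathbb R$. Internal isometries are therefore homeomorphisms. Paths and homotopies are internal continuous maps on ${}^*[0,1]$ and its square, and *component* means path component. Elementary topological facts, such as the intermediate value theorem, apply to them by transfer.

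Put $U=\{t>0:\nu(t)=1\}$ and $W(D)=C_\tau(D)\times U$.

**Lemma 7.1.** *An equivalence $X(D)\to X(D')$ induces an internal isometry $W(D)\to W(D')$.*

*Proof.* For $t\in U$ define $\theta_t:C_\tau(D)\to C_t(D)$ by $x_\tau(i,\xi)\mapsto x_t(i,\xi)$ and $[w]\mapsto[w]$. On a strand of $(u,w)$, this map is affine with slope of order $0$. It preserves the level, which is $\min\{\alpha_w,\alpha_u+\nu(\xi)\}$. So it preserves positions and boxes, and it is an isometry by (1).

By (2) and transfer, there is a real $M$ with $|\Psi_t\theta_tx-\Psi_{t'}\theta_{t'}x|\le M|t-t'|$. Together with Proposition 4.2, this shows that
$$(x,t)\longmapsto(t,\Psi_t\theta_tx)$$
is an internal isometry from $W(D)$ onto $\{p\in{}^*X(D):\nu(p)=1\}$.

The extension to ${}^*\mathbb R$ of a bi-Lipschitz germ fixing $0$ preserves both $\nu(p)$ and $\nu(p-p')$. It therefore restricts to an internal isometry between these sets. ∎

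### Recognizing the tree

All radii below are finite and at least $1$. Call an open ball of radius $\rho$ in $W(D)$ *flat* if it is internally isometric to $F\times\mathfrak m_\rho\times\mathfrak m_\rho$, where $F$ is a finite set with an order function. Internal isometries preserve flatness, and an open ball contained in a flat ball is flat.

The *core* of $D$ is the tree obtained by deleting the coils and their edges.

**Lemma 7.2.** *If $D$ is reduced, the non-flat open balls of $W(D)$ are exactly the sets $B(e,\rho)\times(t+\mathfrak m_\rho)$, where $e$ is an edge of the core and $t\in U$.*

*Proof.* All other open balls are flat, by (M2), formula (1) and Lemma 4.1.

Each ball in the statement contains one whose edge ends at a leaf of the core. So let $e=(u,w)$, with $w$ a leaf of the core, and suppose that $B=B(e,\rho)\times(t+\mathfrak m_\rho)$ is flat. From the product description, $B$ has the following properties.

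1. Every loop in $B$ is contractible in $B$.
2. Every point of $B$ has a neighbourhood internally homeomorphic to an open disc.
3. Two points $x,y$ of one component are joined by a path in $B$ along which $\omega(x,\cdot)\ge\omega(x,y)$.
4. For distinct components $P,Q$, the number $\max_{y\in Q}\omega(x,y)$ is independent of $x\in P$.

If $w$ has a child, that child is a coil. A circle of the coil is a component of the graph $C_\tau(D)$ and lies in $B(e,\rho)$. This contradicts property 1. Hence $w$ is a leaf of $D$.

If $w$ is infinite, then near $([w],t)$ the space consists of $|S_e|$ half-planes glued along a line. Property 2 forces $|S_e|=2$. If $w$ is finite, then $\iota_w$ pairs the strands of $e$. In both cases the strands form pairs $\{i,i'\}$ joined at $w$, and these pairs index the components of $B$.

Let $\rho<\lambda<\alpha_w$ and $\nu(r)=\lambda$. A path in $B(e,\rho)$ from $(i,r)$ to $(i',r)$ passes through the junction of these two strands. The order between $(i,r)$ and the junction is $\lambda$. Property 3 and (M1) give
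$$q_{ii'}(\lambda)=\lambda.$$

Let $\{j,j'\}$ be another pair. By (D2), $\min\{q_{ij}(\lambda),q_{ij'}(\lambda)\}\le q_{jj'}(\lambda)=\lambda$, so this minimum equals $\lambda$. By property 4 and (M1), the corresponding maximum is a constant $c$ that depends only on the two pairs. This holds for every $\lambda\in(\rho,\alpha_w)$, so $c$ exceeds every such $\lambda$. Since $q_{ij}$ and $q_{ij'}$ are affine, one of them is the identity and the other is the constant $c$.

Fix a strand $i_0$ and such a $\lambda$, and let $A=\{j:q_{i_0j}(\lambda)>\lambda\}$. This set contains exactly one strand of each pair. For distinct $i,j\in A$ we have $q_{ij}(\lambda)>\lambda$, so $q_{ij}=c$. It follows in turn that $q_{ij'}$ and $q_{i'j}$ are the identity, and that $q_{i'j'}=c$.

Thus $w$ is a trivial leaf. It is not a coil, because it lies in the core. This contradicts the assumption that $D$ is reduced. ∎

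For a core edge $e=(u,w)$ and $\alpha_u\le\rho<\alpha_w$, call $T(e,\rho)=B(e,\rho)\times U$ a *tube of radius $\rho$*.

**Lemma 7.3.** *If $D$ and $D'$ are reduced, every internal isometry $H:W(D)\to W(D')$ maps each tube onto a tube of the same radius.*

*Proof.* By Lemma 7.2, the union $N_\rho$ of the non-flat open balls of radius $\rho$ is the disjoint union of the finitely many tubes of radius $\rho$. Consider the equivalence relation on $N_\rho$ generated by lying in one open ball of radius $\rho$ and by being joined by a path in $N_\rho$. The map $H$ respects $N_\rho$ and this relation. It suffices to show that the classes are the tubes.

Two points $(x,t)$ and $(y,t')$ of one tube are related through $(x,t')$.

Conversely, consider a path in $N_\rho$ starting at $(x,t)$. The function $d(x,\cdot)$ of Proposition 4.2 is constant modulo $\mathfrak m_\rho$ on each $B(e,\rho)$. So its values along the path meet only finitely many cosets of $\mathfrak m_\rho$. These values form an interval containing $0$, and an interval that meets two cosets meets infinitely many. Hence all the values lie in $\mathfrak m_\rho$, and the path stays in one tube. ∎

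### Recovering the decorations

The monodromy of a coil will be recovered from its orbits.

**Lemma 7.4.** *Let $A$ be a finite set with an order function, and let $g,g'$ be isometries of $A$ with the same orbits. Then $\phi g=g'\phi$ for some isometry $\phi$ of $A$ that preserves each orbit.*

*Proof.* Use induction on $|A|$, the case $|A|=1$ being clear. Let $\mu$ be the least order between points of $A$. Partition $A$ into the open balls of radius $\mu$. There are at least two, and points in different balls have order exactly $\mu$.

The maps $g$ and $g'$ have the same orbits on the set of balls. In each such orbit, of length $k$ say, choose a ball $B$. The maps $g^k$ and $g'^k$ have the same orbits on $B$, namely the nonempty intersections of $B$ with the orbits of $g$. By induction they are conjugate by an orbit-preserving isometry $\phi$ of $B$. Extend it by $\phi(g^nx)=g'^n\phi(x)$ for $x\in B$ and $0\le n<k$. ∎

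**Proof of Theorem A(2).** Let $H:W(D)\to W(D')$ be given by Lemma 7.1. By Lemma 7.3, $H$ and $H^{-1}$ preserve tubes and their radii.

Let $E$ be the set of all exponents of the two cores. Insert removable vertices in the core edges so that every core edge joins consecutive elements of $E$. This changes neither the models nor the tubes. The original diagrams are recovered by erasing all removable vertices. So it suffices to show that the subdivided diagrams are isomorphic.

*The core.* For a core edge $e=(u,w)$ of $D$, define $e'$ by $H(T(e,\alpha_u))=T(e',\alpha_u)$. This is a bijection between the core edges that preserves the exponents of their ends. Inclusion of tubes describes which edges descend from which. So we obtain an isomorphism of rooted cores, and we use it to identify them.

For $\alpha_u\le\rho<\alpha_w$, the tube $T(e,\rho)$ is the only tube of radius $\rho$ inside $T(e,\alpha_u)$. Hence $H(T(e,\rho))=T(e',\rho)$.

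Define $\bar\pi(x,t)$ to be $\pi(x)$, with each coil edge collapsed to its parent vertex. This point of the core is determined by the tubes that contain $(x,t)$. Therefore $\bar\pi\circ H=\bar\pi$.

*Strands and affine functions.* The preimage under $\bar\pi$ of the interior of a core edge $e=(u,w)$ is
$$S_e\times\{r>0:\alpha_u<\nu(r)<\alpha_w\}\times U.$$
Its components are indexed by $S_e$. So $H$ induces a bijection $S_e\to S_{e'}$. On this set $H$ preserves levels and orders. By (M1), the bijection preserves the functions $q_{ij}$.

*Involutions.* Let $w$ be a finite vertex of the core. Let $O_w$ be the union of $w$ and the interiors of the core edges at $w$. The set $\bar\pi^{-1}(O_w)$ has two kinds of components:

- one for each pair $\{i,\iota_wi\}$ of strands of core edges at $w$;
- one component $\Theta\times U$ for each circle $\Theta$ of a coil attached to $w$.

The components of the second kind are exactly those contained in $\bar\pi^{-1}(w)$, so $H$ preserves each kind. Those of the first kind show that our bijections commute with $\iota_w$ on the strands of core edges.

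*Coils.* By (1) and Lemma 4.1, two components of the second kind belong to the same coil exactly when they contain points whose order exceeds $\alpha_w$. So $H$ matches the coils attached to $w$ in the two diagrams.

Take a coil with data $(A,q,g)$, and let $(\tilde A,\tilde q,\tilde g)$ be the data of the matching coil. Every open ball of radius $\alpha_w$ in the first coil, times $U$, is built from copies of $A\times\mathfrak m_{\alpha_w}\times\mathfrak m_{\alpha_w}$, which are open balls of $W(D)$. In such a copy the components are indexed by $A$, and the largest order between components $i$ and $j$ is $q_{ij}$. They lie in the same set $\Theta\times U$ exactly when $i$ and $j$ lie in one orbit of $g$. The same description holds for the second coil.

Restricting $H$ to one such copy therefore gives an isometry $(A,q)\to(\tilde A,\tilde q)$ that takes the orbits of $g$ to those of $\tilde g$. By Lemma 7.4 we may modify it so that it conjugates $g$ to $\tilde g$. The exponent of a coil in a reduced diagram is determined by $q$. Hence the two coils are isomorphic.

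Together these bijections form an isomorphism of diagrams. ∎

## 8. Consequences

**Proof of Corollary B.**

(1) Equivalent germs have isomorphic reduced diagrams, by Theorem A. By Propositions 5.2 and 6.1, their Valette links are definably isometric. Lemma 3.1 gives a definable equivalence that preserves $t=|x|$.

(2) For a diagram over $\mathbb Q$, Proposition 4.2 gives an explicit semialgebraic formula over $\mathbb Q$ for $X(D)$. Enumerate all pairs consisting of a reduced diagram $D$ over $\mathbb Q$ and a formula over $\mathbb Q$. For each pair, use Tarski's decision procedure to test whether the formula defines an equivalence $X\to X(D)$. This is a first-order condition.

By Theorem A(1), some semialgebraic equivalence exists. By Tarski's transfer principle its coefficients can be taken real algebraic, and then it is definable over $\mathbb Q$. So the enumeration stops. By Theorem A(2) the diagram found is unique up to isomorphism, and isomorphism of diagrams is a finite check.

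(3) Birbrair, Fernandes and Jelonek [BFJ, Theorem 5.9] prove the following. If $X\subset\mathbb R^n$ is a closed semialgebraic germ of dimension $k$ and $n\ge2k+1$, then every semialgebraic bi-Lipschitz embedding $(X,0)\to(\mathbb R^n,0)$ extends to a semialgebraic bi-Lipschitz germ of $(\mathbb R^n,0)$ that is isotopic to the identity. Apply this to the map given by (1). ∎

**Marked subsets.** Consider tuples $(X;Y_1,\dots,Y_k)$, where $X$ is a surface germ and the $Y_l\subset X\setminus\{0\}$ are definable. Equivalences must respect each $Y_l$. The *colour* of a point is the set of indices $l$ for which it lies in $Y_l$.

A *coloured diagram* assigns a subset of $\{1,\dots,k\}$ to each strand and each infinite vertex, and its involutions must preserve these colours. A point of the model has the colour of its strand if $r>0$, and $[w]$ has the colour of $w$. An infinite leaf now counts as trivial only if, in addition, it has the same colour as both of its strands. The definition of "reduced" is otherwise unchanged.

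**Theorem C.** *Theorem A holds for tuples and coloured diagrams.*

*Proof.* In Step 1 of Proposition 5.2, enlarge $Z$ so that the colour is constant on each graph over an open gap. This is possible by o-minimality, and it yields a coloured diagram. The moves of Proposition 6.1 preserve colours, provided a coil that becomes infinite is given the colour of its strands. This proves the first part.

For the second part, require in the definition of a flat ball that the colour be constant on each component. The balls shown to be flat in Lemma 7.2 have this property. In the other direction, it supplies the extra condition needed for an infinite leaf to be trivial. So Lemmas 7.2 and 7.3 still hold.

The resulting bijections of core strands and infinite core vertices preserve colours, because $H$ does. On a coil the colour is constant along each circle, and the correction from Lemma 7.4 preserves each orbit. So the isomorphism of diagrams preserves colours. ∎

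Bi-Lipschitz maps extend to closures, so Theorem C classifies non-closed definable germs of dimension at most two, once one records whether they contain the origin. Marking each triangle and its initial boundary arc classifies all finite tuples of oriented Hölder triangles. This includes the pairs studied in [BG1, BG3], and needs neither normal embedding nor a boundary condition.
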